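\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\MinVol}{\mathrm{MinVol}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}\ }
\newcommand{\stopp}{\hfill$\square$\bigskip}

\begin{document}

\title{Steinberg modules and an obstruction to collapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be an irreducible locally symmetric manifold of noncompact type, with finite volume and $\Q$-rank $q\geq 3$. Its simplicial volume is zero. We show that if $\dim M$ is large in terms of $q$, then $M$ has no $F$-structure of positive rank. Hence $M$ does not collapse with bounded curvature, and its minimal volume is positive.

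The obstruction comes from the Frobenius map in characteristic $p$. It also shows that, for every $c$, a surgery of codimension at least $c$ can turn a closed manifold of zero minimal volume into one of positive minimal volume.
\end{abstract}

\section{Introduction and main results}

Let $M$ be a smooth $n$-manifold without boundary, and consider the complete metrics on $M$ with $|\sec|\leq 1$. The infimum of their volumes is the \textsl{minimal volume} $\MinVol(M)$ of Gromov \cite{G}. We say that $M$ \textsl{collapses} if these metrics can have arbitrarily small injectivity radius at all points at once. A lower bound for the injectivity radius at one point gives a lower bound for the volume, so a manifold that does not collapse has positive minimal volume. The converse fails even for closed manifolds \cite[Example 1.9]{CG1}. We are concerned with two problems: whether a locally symmetric space of noncompact type and finite volume can collapse, and whether surgeries of high codimension preserve the vanishing of $\MinVol$.

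The usual obstruction is the simplicial volume. It is positive for closed locally symmetric spaces of noncompact type, by Lafont and Schmidt \cite{LaS}, and for cusped hyperbolic manifolds and Hilbert modular varieties \cite{G,LS2}. However, it vanishes for every product of three open manifolds \cite[p.59]{G}, and for every locally symmetric space of $\Q$-rank at least $3$, by L\"oh and Sauer \cite[Theorem 1.1]{LS1}.

Connell and Farb \cite{CF} stated the positivity of $\MinVol$ for finite volume spaces without certain small local factors. As pointed out in \cite[\S 1.2]{LS1}, the published argument covers only those metrics for which the identity map to the locally symmetric metric is Lipschitz. L\"oh and Sauer report that Connell explained to them a modification removing this condition; to our knowledge it has not appeared. Our first result excludes collapsing itself, with no Lipschitz condition, in all but finitely many dimensions for each $\Q$-rank.

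\head{Theorem A.} \textsl{For every $q\geq 3$ there is an integer $n(q)$ such that no irreducible locally symmetric manifold $M$ of noncompact type, with finite volume, $\Q$-rank $q$ and dimension at least $n(q)$, collapses. In particular, $\MinVol(M)>0$.}

\bigskip

For a fixed $q$, this applies to the torsion free subgroups of finite index in $SO(m,q;\mathbb{Z})$ with $m$ large, and in $SL_{q+1}(\mathcal{O}_k)$ for all number fields $k$ of large degree. There is a parallel result for products.

\head{Theorem B.} \textsl{For every $q\geq 1$ there is an integer $n'(q)$ such that no product of $q$ noncompact hyperbolic manifolds of finite volume, each of dimension at least $n'(q)$, collapses.}

\bigskip

We turn to the second problem. Paternain and Petean \cite[Question 2]{PP} asked whether surgeries of codimension at least $3$ preserve volume collapse under a lower curvature bound, as a route to the collapse of simply connected manifolds. For the two-sided bound we show that no restriction to a fixed codimension yields such a surgery theorem. Recall that odd dimensional spheres have zero minimal volume.

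\head{Theorem C.} \textsl{For every $c$ there is a closed manifold that does not collapse, and that is obtained from an odd dimensional sphere by surgeries of codimension at least $c$.}

\textsl{In particular, a single surgery of codimension at least $c$ can change the minimal volume from zero to a positive number.}

\bigskip

All three results come from one homological obstruction. Fix $q\geq 1$, let $p$ be the least prime with $p\geq 2q+2$, and put $\F=\F_p$. Let $\Gamma$ be a group of finite cohomological dimension. A \textsl{$\Gamma$-complex} is a finite dimensional ordered simplicial complex with an order preserving action of $\Gamma$. We write $\Gamma_\sigma$ for the stabilizer of a simplex $\sigma$.

Let $\Delta$ be a $\Gamma$-complex of dimension $q-1$ whose reduced homology over $\F$ is concentrated in degree $q-1$. Having the Tits building in mind, we call $\St=\widetilde H_{q-1}(\Delta;\F)$ the \textsl{Steinberg module}. For a subgroup $H\subset\Gamma$ let $\delta(H)$ be the least integer $s$ such that
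\[
H_i(H;\St\otimes L)=0\quad\text{for all } i>s \text{ and all } \F H\text{-modules } L.
\]

\head{Definition 1.1.} A \textsl{boundary system of type $(n,q,d)$} for $\Gamma$ consists of $\Delta$ as above and a second $\Gamma$-complex $Y$, such that

i) every nontrivial virtually abelian subgroup of $\Gamma$ has contractible fixed set in the join $\Delta*Y$;

ii) $\delta(\Gamma_\sigma)\leq n-d$ for $\sigma\in\Delta$, and $\dim\sigma+\delta(\Gamma_\sigma)\leq n-d$ for $\sigma\in Y$.\stopp

By Cheeger and Gromov \cite[Theorem 0.1]{CG2} there is an $\varepsilon_n>0$ such that a complete $n$-manifold with $|\sec|\leq 1$, and with injectivity radius below $\varepsilon_n$ everywhere, carries an $F$-structure of positive rank. It is these structures that we obstruct.

\head{Theorem D.} \textsl{For every $q\geq1$ there is an integer $d(q)$ with the following property. Suppose that $\Gamma$ has a boundary system of type $(n,q,d(q))$. Let $N$ be an oriented $n$-manifold, closed or open, with an $F$-structure of positive rank. Then every map $N\to B\Gamma$ induces the zero map}
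\[
H_{n-q}(N;\St)\longrightarrow H_{n-q}(\Gamma;\St).
\]

\bigskip

The proof compares two effects of the Frobenius map into a derived symmetric power of $\St[q]$. Condition ii) forces this map to be injective on $H_{n-q}(\Gamma;\St)$. On $N$, the Frobenius image of a cohomology class lifts to divided powers of the cochains along the orbits, and high divided powers contribute nothing in the top degree. Derived powers are due to Dold and Puppe \cite{DP}. Their Frobenius and Verschiebung maps were used as a source of obstructions by Petrov \cite{P}, in his work on the de Rham complex.

Section 2 describes the orbit space of an $F$-structure, and Section 3 collects what we need about divided powers. They are combined in Section 4 into a vanishing result for cup products. Theorem D is proved in Section 5, and Theorems A, B and C in Section 6.

\section{The orbit space of an $F$-structure}

Let $N$ be an $n$-manifold with an $F$-structure of positive rank. We use the structure through a regular atlas \cite[\S 1]{CG1} (see also \cite[\S 1.2]{So}). This is a locally finite cover of $N$ by open sets $U_\alpha$ with the following properties.

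a) $U_\alpha$ carries a local system of abelian Lie algebras of vector fields, of dimension $k_\alpha\geq 1$. Each orbit has an invariant neighborhood with a finite normal cover, on which these fields generate an effective torus action normalized by the deck group.

b) If $k_\alpha\leq k_\beta$, then on $U_\alpha\cap U_\beta$ the fields of $U_\alpha$ are among those of $U_\beta$, and $U_\alpha\cap U_\beta$ is a union of orbits of $U_\beta$.

Charts with the same value $k_\alpha=k$ agree on overlaps. We call their orbits \textsl{$k$-orbits}. These are closed flat manifolds of dimension at most $k$.

Choose compact sets $N_\alpha\subset U_\alpha$ that cover $N$, and let $N_k$ be the union of those with $k_\alpha=k$. We enlarge the $N_\alpha$ in order of decreasing $k_\alpha$. First add to $N_\alpha$ the $k_\alpha$-orbits that meet it. Then, for $l=k_\alpha+1,\dots,n$ in turn, add the $l$-orbits that meet $N_\alpha\cap N_l$. By b), $N_\alpha$ remains a compact subset of $U_\alpha$. We obtain a closed cover $N_1,\dots,N_n$ of $N$ such that
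\[
N_j\cap N_k \text{ is a union of } k\text{-orbits whenever } j\leq k. \tag{2.1}
\]

For $x\in N$ let $k(x)$ be the largest $k$ with $x\in N_k$. By (2.1) the $k(x)$-orbits of the points $x$ partition $N$. Let $\pi:N\to B$ be the quotient map, regard $k$ as a function on $B$, and put
\[
O_y=\pi^{-1}(y),\qquad \Lambda_y=\pi_1(O_y).
\]
Each $N_j$ either contains $O_y$ or misses it. Take a tubular neighborhood $T_y$ of $O_y$ that is invariant under the $k(y)$-torus. Take it so small that it misses the sets $N_j$ of the second kind, and that $j$-orbits are defined on it for the sets $N_j$ of the first kind. Then $T_y=\pi^{-1}(V_y)$ for an open set $V_y\subset B$. Since such tubes are arbitrarily small, $\pi$ is proper and $B$ is locally compact, separable and metrizable.

The equivariant projection $T_y\to O_y$ sends $j$-orbits to $j$-orbits whenever $O_y\subset N_j$. For $z\in V_y$ it induces a homomorphism $r_{yz}:\Lambda_z\to\Lambda_y$, defined up to conjugacy. We have $r_{yz}r_{zz'}=r_{yz'}$ for $z'$ sufficiently close to $z$.

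\head{Lemma 2.1.} \textsl{The set $B_{\geq k}=\{y\mid k(y)\geq k\}$ is closed and has dimension at most $n-k$. In particular, $\dim B\leq n-1$.}

\textsl{In addition, for every $K\geq 1$ there are normal subgroups $\Lambda_y^K\subset\Lambda_y$, virtually abelian of rank at most $K$, such that}

\textsl{i) $\Lambda_y/\Lambda_y^K$ is a crystallographic group of dimension at most $k(y)$, and is trivial if $k(y)\leq K$;}

\textsl{ii) for $z\in V_y$ the image of $r_{yz}(\Lambda_z^K)$ in $\Lambda_y/\Lambda^K_y$ is finite.}

\head{Proof.} The set $B_{\geq k}=\pi(N_k\cup\dots\cup N_n)$ is closed. The locally closed set where $k(y)=l$ embeds locally in the orbit space of a compact Lie group acting on an $n$-manifold with $l$-dimensional principal orbits. So it has dimension at most $n-l$, and the first assertion follows from the countable sum theorem.

Write $O_y=\R^m/\Lambda_y$, with the torus acting by translations. Let $j$ be the largest index at most $K$ with $O_y\subset N_j$. The $j$-orbits in $O_y$ are the images of the cosets of a subspace $E\subset\R^m$ of dimension at most $j$. If there is no such $j$, put $E=0$. Let $\Lambda_y^K$ be the kernel of the action of $\Lambda_y$ on $\R^m/E$. As the $j$-orbits are compact, $E$ is spanned by translations in $\Lambda_y$. This gives i).

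If $\Lambda_z^K$ is nontrivial, its elements are represented by loops in a single $i$-orbit, where $i\leq K$ and $O_z\subset N_i$. Then $O_y\subset N_i$, so $i\leq j$. The projection $T_y\to O_y$ carries these loops into a single $j$-orbit. Hence their images fix a common point of $\R^m/E$, which shows ii).\stopp

The sheaf $\mathcal{H}^j=R^j\pi_*\F$ has stalks $H^j(\Lambda_y;\F)$, whose size may grow with $n$. We shall approximate it by sheaves with small stalks. Let $b(K)$ be the largest total Betti number over $\F$ of a closed flat manifold of dimension at most $K$. It is finite by Bieberbach's theorem.

\head{Lemma 2.2.} \textsl{Given positive integers $K_1,\dots,K_q$, there are a topological space $\widehat B$ and a continuous map $\rho:\widehat B\to B$ with the following properties, where $B_0\subset B$ is any open set.}

\textsl{i) For every sheaf $\mathcal{G}$ on $B_0$, the map $\mathcal{G}\to R\rho_*\rho^*\mathcal{G}$ is an isomorphism.}

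\textsl{ii) For $1\leq j\leq q$ there is a surjection $\rho^*\mathcal{H}^j\to\mathcal{L}_j$ onto a sheaf with stalks of dimension at most $b(K_j)$. It is bijective over the points with $k(y)\leq K_j$.}

\textsl{iii) Let $K\geq1$, and let $\mathcal{E}$ be a bounded complex on $\rho^{-1}(B_0)$ whose cohomology sheaves lie in degrees at most $K/2$ and vanish over the points with $k(y)\leq K$. Then $H^n_c(B_0;R\rho_*\mathcal{E})=0$.}

\head{Proof.} For subgroups $H,H'$ of a group write $H\preceq H'$ if some subgroup of $H$, of finite index prime to $p$, is conjugate to a subgroup of $H'$. This relation is preserved by homomorphisms. It is transitive, because an action on a set of order prime to $p$ has an orbit of order prime to $p$. If $H\preceq H'$, then by transfer a mod $p$ cohomology class that vanishes on $H'$ also vanishes on $H$.

Let $\Sigma_y^K$ be the set of conjugacy classes of subgroups $H$ with $\Lambda_y^K\subset H\subset\Lambda_y$ and $H/\Lambda_y^K$ a finite $p$-group. On this set $\preceq$ is inclusion up to conjugacy. By Lemma 2.1 it is a finite poset with a least element. A finite subgroup of $\Lambda_y/\Lambda_y^K$ embeds in $GL_{k(y)}(\mathbb{Z})$. By Minkowski's bound, the chains in $\Sigma_y^K$ therefore have length at most
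\[
\sum_{i\geq0}\frac{k(y)}{p^i(p-1)}=\frac{p\,k(y)}{(p-1)^2}\leq\frac{k(y)}{2q}.
\]
So the chains in $\Sigma_y=\Sigma_y^{K_1}\times\dots\times\Sigma_y^{K_q}$ have length at most $k(y)/2$.

Let $z\in V_y$ and $H\in\Sigma_z^K$. The image of $r_{yz}(H)$ in $\Lambda_y/\Lambda_y^K$ is finite. The preimage of one of its Sylow $p$-subgroups is the least $H'\in\Sigma_y^K$ with $r_{yz}(H)\preceq H'$. Put $\widehat B=\{(y,S)\mid S\in\Sigma_y\}$, with $\rho$ the projection. We have just defined maps
\[
f_y:\rho^{-1}(V_y)\longrightarrow\Sigma_y,
\]
which restrict to the identity on $\rho^{-1}(y)$. For $S\in\Sigma_y$ and an open set $V$ with $y\in V\subset V_y$, set
\[
W(y,S,V)=\{u\in\rho^{-1}(V)\mid f_y(u)\preceq S\}.
\]
If $(z,S')$ lies in this set, then by transitivity so does $W(z,S',V')$ for small $V'$. Hence these sets are the basic open neighborhoods of $(y,S)$ for a topology on $\widehat B$, in general not Hausdorff. The maps $\rho$ and $f_y$ are continuous, the open sets of $\Sigma_y$ being the downward closed ones.

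Let $\mathcal{G}$ be a sheaf defined near $\rho^{-1}(y)$, and take the Leray spectral sequence of $f_y:\rho^{-1}(V)\to\Sigma_y$. The stalk of $R^tf_{y*}\mathcal{G}$ at $S$ is $H^t(W(y,S,V);\mathcal{G})$. Its colimit over $V$ is $\mathcal{G}_{(y,S)}$ for $t=0$, and is zero for $t>0$. Sheaf cohomology on $\Sigma_y$ is computed by a finite complex indexed by the chains, so it commutes with this colimit. Thus
\[
(R^s\rho_*\mathcal{G})_y=H^s(\Sigma_y;\mathcal{G}),\quad\text{which is zero if } s>k(y)/2. \tag{2.2}
\]
Since $\Sigma_y$ is contractible, we get i).

For ii), consider at $(y,H_1,\dots,H_q)$ the kernel of the restriction $H^j(\Lambda_y;\F)\to H^j(H_j;\F)$. By the remark on transfer, a germ in this kernel stays in the kernels at all nearby points. So the kernels form a subsheaf of $\rho^*\mathcal{H}^j$. Let $\mathcal{L}_j$ be the quotient. The group $H_j$ is torsion free and virtually abelian of rank at most $K_j$, so it is the fundamental group of a closed flat manifold of dimension at most $K_j$. If $k(y)\leq K_j$, then $H_j=\Lambda_y$. This shows ii).

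Finally, let $\mathcal{G}$ be a cohomology sheaf of $\mathcal{E}$. By (2.2), $R^s\rho_*\mathcal{G}$ is supported on $B_{\geq k}$ with $k=\max(2s,K+1)$. By Lemma 2.1, $H_c^t(B_0;R^s\rho_*\mathcal{G})$ vanishes unless
\[
s+t\leq s+n-k\leq n-k/2<n-K/2.
\]
The hypercohomology spectral sequence now gives iii).\stopp

\section{Divided powers and the Frobenius map}

Let $m$ be a power of $p$. For an $\F$-vector space $L$, let $D^mL$ and $\Sym^mL$ be the invariants and the coinvariants of the symmetric group on $L^{\otimes m}$. There are natural linear maps
\[
\Fr:L\to\Sym^mL,\qquad V:D^mL\to L.
\]
The \textsl{Frobenius} is $\Fr(x)=x^m$. The \textsl{Verschiebung} $V$ is characterized by $\lambda\circ V=\lambda^{\otimes m}$ for all $\lambda\in L^*$. We use the same letters for their iterates on composites of such functors.

We identify a simplicial module $U$ with its normalized chain complex, placed in nonpositive cohomological degrees, and we apply $\Sym^m$ to $U$ degreewise. Likewise, a complex of sheaves $\mathcal{B}$ in nonnegative degrees corresponds by Dold--Kan to a cosimplicial sheaf, and we apply $D^m$ to it degreewise. This construction commutes with stalks and pullbacks.

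On stalks a quasi-isomorphism is a cosimplicial homotopy equivalence, and every functor preserves these. Hence $D^m$ is a functor on the derived category of complexes in nonnegative degrees. If the cohomology sheaves of $\mathcal{B}$ lie in degrees at most $a$, then those of $D^m\mathcal{B}$ lie in degrees at most $ma$ \cite{DP}. Similarly, if the normalized complex of $U$ has length at most $a$, then that of $\Sym^mU$ has length at most $ma$.

\head{Lemma 3.1.} \textsl{Let $\mathcal{L}$ be a sheaf whose stalks have dimension less than $m$. For $j\geq 1$ the map $V:D^m(\mathcal{L}[-j])\to\mathcal{L}[-j]$ is zero in the derived category.}

\head{Proof.} For a finite pointed simplicial set $X$ write $\mathcal{L}^X$ for the cosimplicial sheaf of pointed maps $X\to\mathcal{L}$. Put $\mathcal{G}=\mathcal{L}^{S^1}$ and $X=S^{j-1}$. The diagonal cosimplicial sheaf $\mathcal{G}^X$ represents $\mathcal{L}[-j]$. The evaluations at the simplices of $X$ factor $V$ as
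\[
D^m(\mathcal{G}^X)\longrightarrow(D^m\mathcal{G})^X\longrightarrow\mathcal{G}^X.
\]
If $L$ is a stalk of $\mathcal{L}$, the corresponding stalk of $D^m\mathcal{G}$ is dual to the weight $m$ part of the bar construction on the polynomial algebra $\Sym(L^*)$. The homology of that part is $\bigwedge^mL^*=0$. So $D^m\mathcal{G}$ is acyclic, and by Eilenberg--Zilber so is $(D^m\mathcal{G})^X$.\stopp

\noindent\textbf{Lemma 3.2.} \textsl{On a space with a family of supports $\varphi$, let $\mathcal{B}$ be a complex of sheaves in nonnegative degrees, and let $U$ be a simplicial local system with bounded normalized complex. For every $e\in H^0_\varphi(\mathcal{B}\otimes U)$ there is a class $e'\in H^0_\varphi(D^m\mathcal{B}\otimes\Sym^mU)$ with}
\[
(V\otimes1)e'=(1\otimes\Fr)e.
\]

\head{Proof.} For vector spaces $L,L'$ and $x\in L\otimes L'$, project $x^{\otimes m}$ to $L^{\otimes m}\otimes\Sym^mL'$. The result is symmetric in the first factor. This defines a natural map of pointed sets
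\[
\gamma:L\otimes L'\longrightarrow D^mL\otimes\Sym^mL'.
\]
If $x=\sum x_i\otimes u_i$ and $\lambda\in L^*$, then
\[
(\lambda V\otimes1)\gamma(x)=\Big(\sum\lambda(x_i)u_i\Big)^m=\sum\lambda(x_i)u_i^m.
\]
Hence $(V\otimes1)\gamma=1\otimes\Fr$. By naturality, $\gamma$ sheafifies to a map $\mathcal{B}\otimes U\to D^m\mathcal{B}\otimes\Sym^mU$ of cosimplicial simplicial sheaves of pointed sets.

It remains to see that such a nonlinear map acts functorially on $H^0_\varphi$. Apply the cosimplicial Godement resolution, take sections with supports in $\varphi$, and pass to the diagonal of the two cosimplicial directions. These operations are functorial on sheaves of pointed sets. They produce a cosimplicial simplicial vector space $A$ whose total complex computes hypercohomology. By \cite[\S 2]{Bo}, the zeroth homology of that complex is naturally $\pi_0\mathrm{Tot}\,A$, which depends only on the underlying cosimplicial simplicial set. We may therefore take $e'=\gamma_*e$.\stopp

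\section{Cup products on a manifold with an $F$-structure}

Put $a_0=1$, and for $1\leq j\leq q$ define in turn
\[
K_j=2(j+1)a_{j-1},\qquad m_j=\text{the least power of } p \text{ above } b(K_j),\qquad a_j=a_{j-1}m_j. \tag{4.1}
\]
These integers depend only on $q$. Let $\Phi_0$ be the identity functor, and set
\[
\Phi_j=D^{m_1}\circ\dots\circ D^{m_j},\qquad \Psi=\Sym^{m_1}\circ\dots\circ\Sym^{m_q}.
\]

Let $\pi:N\to B$ be as in Section 2, let $B_0\subset B$ be open, and put $N_0=\pi^{-1}(B_0)$. We use two families of closed subsets of $B_0$. The family $\varphi$ consists of those that are relatively compact in $B$, and the family $\psi$ of those that are closed in $B$. A member of $\varphi$ meets a member of $\psi$ in a compact set.

\head{Proposition 4.1.} \textsl{Let $U$ be a simplicial local system on $B_0$ whose normalized chain complex lies in homological degrees $0,\dots,q$. Then for all classes}
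\[
e\in H^0_{\pi^{-1}\varphi}(N_0;\pi^*U),\qquad w\in H^n_\psi(B_0;(\Psi U)^*)
\]
\textsl{the product $\pi^*w\cup\Fr(e)\in H^n_c(N_0;\F)$ is zero.}

\bigskip

Put $\mathcal{B}_j=\tau_{\geq1}\tau_{\leq j}R\pi_*\F$ on $B_0$. The proposition rests on the following lemma, which we prove afterwards.

\head{Lemma 4.2.} \textsl{The map $V:H_c^n(B_0;\Phi_q\mathcal{B}_q)\to H^n_c(B_0;\mathcal{B}_q)$ is zero.}

\head{Proof of Proposition 4.1.} Since $\pi$ is proper, $e$ is a class in $H^0_\varphi(B_0;R\pi_*\F\otimes U)$. Put $\mathcal{A}=\tau_{\leq q}R\pi_*\F$. The complex $(\tau_{>q}R\pi_*\F)\otimes U$ lies in positive degrees, so $e$ lifts to $H^0_\varphi(B_0;\mathcal{A}\otimes U)$. For such a lift it suffices to show that $w\cup\Fr(e)$ vanishes in $H^n_c(B_0;\mathcal{A})$.

The fibers of $\pi$ are connected, so there is an exact triangle $\F\to\mathcal{A}\to\mathcal{B}_q$. As $\dim B_0<n$, the map $H^n_c(B_0;\mathcal{A})\to H^n_c(B_0;\mathcal{B}_q)$ is injective. Let $\bar e$ be the image of $e$ in $H^0_\varphi(B_0;\mathcal{B}_q\otimes U)$. Applying Lemma 3.2 with $m=m_q,\dots,m_1$, we get
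\[
e'\in H^0_\varphi(B_0;\Phi_q\mathcal{B}_q\otimes\Psi U)\quad\text{with}\quad (V\otimes1)e'=\Fr(\bar e).
\]
Then $w\cup\Fr(\bar e)=V(w\cup e')$, and this is zero by Lemma 4.2.\stopp

\noindent\textbf{Proof of Lemma 4.2.} Take $\rho:\widehat B\to B$ from Lemma 2.2, with the $K_j$ of (4.1). We work on $\rho^{-1}(B_0)$, keep the notation $\mathcal{B}_j$ for the pullbacks, and write $h(\mathcal{E})=H^n_c(B_0;R\rho_*\mathcal{E})$. By i) of Lemma 2.2 it suffices to prove
\[
V:h(\Phi_j\mathcal{B}_j)\to h(\mathcal{B}_j)\ \text{ is zero for } 0\leq j\leq q. \tag{4.2}
\]
This holds for $j=0$, since $\mathcal{B}_0=0$. Assume it for $j-1$, and form an exact triangle
\[
\mathcal{C}\longrightarrow\mathcal{B}_j\longrightarrow\mathcal{L}_j[-j],
\]
where the second map passes through $\rho^*\mathcal{H}^j[-j]$. The cohomology sheaves of $\mathcal{C}$ lie in degrees $1,\dots,j$.

The map $\mathcal{B}_{j-1}\to\mathcal{B}_j$ lifts to $\alpha:\mathcal{B}_{j-1}\to\mathcal{C}$. By ii) of Lemma 2.2, $\alpha$ is a quasi-isomorphism over the points with $k(y)\leq K_j$. Hence the cohomology sheaves of the cone of $\Phi_{j-1}\alpha$ vanish over those points. They lie in degrees at most $ja_{j-1}\leq K_j/2$. By iii) of Lemma 2.2 the map
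\[
h(\Phi_{j-1}\mathcal{B}_{j-1})\longrightarrow h(\Phi_{j-1}\mathcal{C})
\]
is onto. The inductive hypothesis and the naturality of $V$ now show that
\[
V:h(\Phi_{j-1}\mathcal{C})\to h(\mathcal{C})\ \text{ is zero.} \tag{4.3}
\]

On the other hand, the composite $D^{m_j}\mathcal{B}_j\to\mathcal{B}_j\to\mathcal{L}_j[-j]$ factors through the Verschiebung of $\mathcal{L}_j[-j]$. It is zero by Lemma 3.1, because $m_j>b(K_j)$. So $V:D^{m_j}\mathcal{B}_j\to\mathcal{B}_j$ lifts to a map $\beta:D^{m_j}\mathcal{B}_j\to\mathcal{C}$. By naturality, the Verschiebung of $\Phi_j\mathcal{B}_j$ is the composite
\[
\Phi_{j-1}D^{m_j}\mathcal{B}_j\xrightarrow{\ \Phi_{j-1}\beta\ }\Phi_{j-1}\mathcal{C}\xrightarrow{\ V\ }\mathcal{C}\longrightarrow\mathcal{B}_j.
\]
Thus (4.3) implies (4.2) for $j$.\stopp

\section{The obstruction}

We prove Theorem D with
\[
d=d(q)=q(a_q+1)+2. \tag{5.1}
\]
Let $(\Delta,Y)$ be a boundary system of type $(n,q,d)$, and put $Z=\Delta*Y$.

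For a $\Gamma$-complex $X$ with cone $CX$, let $C(X)$ be the simplicial chain complex of the pair $(CX,X)$ over $\F$. The cone point spans a subcomplex $\F\subset C(X)$. We have $C(Z)=C(\Delta)\otimes C(Y)$, and $C(\Delta)$ is quasi-isomorphic to $\St[q]$. Let $U$ be the reduced simplicial $\F$-module spanned by the pointed simplicial set $C\Delta/\Delta$. Its normalized complex is $C(\Delta)$, so that
\[
H_n(\Gamma;U)=H_{n-q}(\Gamma;\St).
\]

\head{Lemma 5.1.} \textsl{The composite}
\[
H_n(\Gamma;U)\xrightarrow{\ \Fr\ }H_n(\Gamma;\Psi U)\longrightarrow H_n(\Gamma;C(Z)\otimes\Psi U)
\]
\textsl{is an isomorphism.}

\head{Proof.} By Shapiro's lemma, $\delta(H')\leq\delta(H)$ for $H'\subset H$. Equality holds if the index is finite. Indeed, an $H$-module $L$ then embeds in $\mathrm{Ind}_{H'}^HL$, and the functor $H_s(H;\St\otimes-)$ is left exact for $s=\delta(H)$.

Say that a bounded complex $L$ has \textsl{size at most $t$} if it has a finite filtration whose quotients are direct summands of sums of modules $\mathrm{Ind}_H^\Gamma L'$, placed in homological degrees $i$ with $i+\delta(H)\leq t$. In that case Shapiro's lemma gives
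\[
H_j(\Gamma;C(\Delta)\otimes L)=0\quad\text{for } j>t+q. \tag{5.2}
\]

By ii) of Definition 1.1, $C(\Delta)/\F$ has size at most $n-d+q$. The normalized complex of $\Psi U$ has length at most $qa_q$, so $(C(Y)/\F)\otimes\Psi U$ has size at most $n-d+1+qa_q$.

In each simplicial degree, $\Psi U$ has a basis of iterated monomials which $\Gamma$ permutes. The power of the cone point spans $\Fr(\F)$. Any other monomial involves a finite nonempty set of vertices of $\Delta$. Its stabilizer $H$ therefore has a subgroup of finite index fixing a vertex, and $\delta(H)\leq n-d$. The normalized complex is a direct summand of the unnormalized one. Hence $\Psi U/\Fr(\F)$ has size at most $n-d+qa_q$.

It follows that the cokernels of both inclusions
\[
\F\longrightarrow C(\Delta),\qquad \F\longrightarrow C(Y)\otimes\Psi U
\]
have size at most $n-d+1+qa_q=n-q-1$. By (5.2), both inclusions induce isomorphisms on $H_n(\Gamma;C(\Delta)\otimes-)$.

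The map of the lemma is induced by
\[
\F\otimes U\longrightarrow C(\Delta)\otimes U\longrightarrow C(\Delta)\otimes C(Y)\otimes\Psi U.
\]
Since $U$ is identified with $C(\Delta)$, the first arrow is an isomorphism on $H_n$. The source and the target of the second arrow receive compatible isomorphisms from $H_n(\Gamma;C(\Delta)\otimes\F)$, so it is an isomorphism on $H_n$ as well.\stopp

\noindent\textbf{Proof of Theorem D.} Suppose that $\theta\in H_n(N;U)$ has nonzero image in $H_n(\Gamma;U)$. By Poincar\'e duality, $\theta=e\cap[N]$ for some $e\in H^0_c(N;U)$. Put
\[
(E,E')=(E\Gamma\times_\Gamma CZ,\ E\Gamma\times_\Gamma Z).
\]
Then $E\simeq B\Gamma$, and $H_*(E,E';\Psi U)=H_*(\Gamma;C(Z)\otimes\Psi U)$. By Lemma 5.1 there is a class $w\in H^n(E,E';(\Psi U)^*)$ whose pullback $w_N$ to $N$ satisfies
\[
\langle w_N\cup\Fr(e),[N]\rangle=\pm\langle w_N,\Fr(\theta)\rangle\neq0. \tag{5.3}
\]
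We show that $w_N$ comes from the orbit space, in the manner required by Proposition 4.1.

Let $\widetilde N\to N$ be the principal $\Gamma$-cover, and let $A_y\subset\Gamma$ be the image of $\Lambda_y$. The set $B_0=\{y\mid A_y=1\}$ is open. Over $B_0$ the cover descends to a principal $\Gamma$-cover of $B_0$.

The components of the preimages in $\widetilde N$ of the tubes $T_y$ form an invariant open cover. Let $\mathcal{N}$ be its nerve. The vertices of a simplex of $\mathcal{N}$ belong to distinct indices $y$. So the stabilizer of a simplex fixes it pointwise and lies in a conjugate of some $A_y$. In particular, it is virtually abelian. Let $\mathcal{N}_s$ be the subcomplex of simplices with nontrivial stabilizer. By i) of Definition 1.1 we can construct a $\Gamma$-map $\mathcal{N}_s\to Z$, one orbit of cells at a time. Extend it to a $\Gamma$-map $\mathcal{N}\to CZ$ that sends a neighborhood of $\mathcal{N}_s$ into $Z$.

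A locally finite partition of unity on $B$, subordinate to the $V_y$, defines a $\Gamma$-map $\widetilde N\to\mathcal{N}$. This map is constant on each component of the preimage of each $O_y$. If $y\notin B_0$, such a component has nontrivial stabilizer, so it is sent into $\mathcal{N}_s$.

Combining the composite $\widetilde N\to CZ$ with a $\Gamma$-map $\widetilde N\to E\Gamma$, we obtain a map
\[
g:(N,N-\pi^{-1}(S))\longrightarrow(E,E'),
\]
where $S\subset B_0$ is closed in $B$. Over $B_0$ the map to $CZ$ descends to the cover of $B_0$, and $\Gamma$-maps to $E\Gamma$ are unique up to homotopy. Hence $g|N_0$ is homotopic, as a map of pairs, to $\bar g\circ\pi$ for some $\bar g:(B_0,B_0-S)\to(E,E')$.

The class $g^*w$ represents $w_N$ and is supported on $\pi^{-1}(S)\subset N_0$. Thus $w_N\cup\Fr(e)$ is the image of
\[
\pi^*(\bar g^*w)\cup\Fr(e|N_0)\in H^n_c(N_0;\F).
\]
Here $\bar g^*w$ has support in $\psi$, and $e|N_0$ has support in $\pi^{-1}\varphi$. The product is zero by Proposition 4.1, contradicting (5.3).\stopp

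\section{Locally symmetric spaces and surgeries}

An $F$-structure of positive rank lifts to every finite cover, so we may pass to finite covers in Theorems A and B.

Let $M$ be as in Theorem A, with $n=\dim M$. By Margulis' arithmeticity theorem \cite{M} we may assume that $M=\Gamma\backslash X$. Here $G$ is a connected adjoint $\Q$-simple group of $\Q$-rank $q$, $X$ is the symmetric space of $G(\R)$, and $\Gamma\subset G(\Q)\cap G(\R)^0$ is a neat arithmetic subgroup. The eigenvalues of an element of $\Gamma$ generate a torsion free group. It follows that every cyclic subgroup of $\Gamma$, and hence every subgroup, has connected Zariski closure.

\head{Lemma 6.1.} \textsl{Let $T\subset G$ be a $\Q$-torus of real rank $t\geq1$, with centralizer $Z_G(T)$. Then}
\[
\cd(\Gamma\cap Z_G(T))\leq n-c\quad\textsl{for some}\quad c\geq\max\big(\tfrac32t,\ \tfrac12n^{1/3}\big).
\]

\head{Proof.} Choose a Cartan involution of $G(\R)$ that preserves the reductive group $Z_G(T)(\R)$. Let $c$ be the codimension in $X$ of the symmetric space of this subgroup. The bound on the cohomological dimension is then clear.

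Write $G=\mathrm{Res}_{k/\Q}G'$, with $G'$ absolutely simple of absolute rank $r$. The group $G(\R)$ has at least $[k:\Q]/2$ simple factors, each of real rank at least $q$. The Galois group permutes the absolutely simple factors of $G$ transitively, so $T$ projects nontrivially to each of them. Hence the Lie algebra of $Z_G(T)(\R)$ is a sum of proper subalgebras, one in each factor. A noncompact simple Lie algebra is generated by the $(-1)$-eigenspace of its Cartan involution. So each factor contributes at least $1$ to $c$, and $c\geq[k:\Q]/2$.

Next, $Z_G(T)$ lies in the centralizer of the maximal $\R$-split subtorus of $T$. That centralizer is a Levi subgroup of a real parabolic subgroup, with unipotent radical $R$, say. The horospherical decomposition of $X$ gives $c\geq\dim R$.

The group $R$ contains the root spaces of at least $t$ simple restricted roots $\alpha$, and those of $\alpha+\beta$ for all simple $\beta$ adjacent to such an $\alpha$. The restricted Dynkin diagram has no isolated vertex, so $\dim R\geq3t/2$. Over $\mathbb{C}$, take a simple root that occurs in $R$. Summing the simple roots along the paths from it to the $r$ vertices of its Dynkin diagram gives $r$ roots of $R$. So $c\geq r$.

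Since $\dim G'\leq4r^2$, we conclude that $n\leq[k:\Q]\dim G'\leq8c^3$.\stopp

\noindent\textbf{Proof of Theorem A.} Let $\Delta$ be the Tits building of $G$ over $\Q$. It has dimension $q-1$ and the homotopy type of a wedge of $(q-1)$-spheres. By Borel and Serre \cite{BS}, $M$ is the interior of a compact manifold $W$, and the boundary of the universal cover of $W$ is homotopy equivalent to $\Delta$, compatibly with $\Gamma$. Therefore
\[
H_{n-q}(M;\St)=H_{n-q}(\Gamma;\St)=H_n(W,\partial W;\F)\neq0. \tag{6.1}
\]
Let $Y$ be the order complex of the poset of nontrivial $\Q$-tori $T$ in which $\Gamma\cap T$ is Zariski dense. We claim that $(\Delta,Y)$ is a boundary system of type $(n,q,d)$ for every $d\leq n^{1/3}/6$.

Let $A\subset\Gamma$ be nontrivial and virtually abelian. Its Zariski closure $H$ is connected, hence commutative.

Suppose first that the unipotent part $H_u$ is nontrivial. By Borel and Tits \cite{BT} there is a parabolic $\Q$-subgroup $P$ that contains the normalizer of $H_u$, and whose unipotent radical contains $H_u$. Then $A$ fixes the simplex $P$. It fixes no opposite simplex, because an opposite parabolic meets the unipotent radical of $P$ trivially. So the convex set $\Delta^A$ contracts along geodesics to the barycenter of $P$ (compare \cite{Se}).

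Suppose next that $H$ is a torus. If $A$ normalizes a torus $T$, then the connected group $H$ centralizes $T$. The inclusions $T\subset TH\supset H$ now contract $Y^A$. In both cases $\Delta^A*Y^A$ is contractible, which is i) of Definition 1.1.

For ii), let $v$ be a vertex of $\Delta$. The simplices having no vertex opposite to $v$ form a subcomplex $\Delta'$. It is a deformation retract of the complement of the antipodes of $v$, so it is contractible. Hence $\St=H_{q-1}(\Delta,\Delta';\F)$ splits as a direct sum indexed by the vertices opposite to $v$ (compare \cite{R}). The group $\Gamma_v$ permutes the summands. The stabilizer of a summand lies in the intersection of two opposite parabolics, which is the centralizer of a nontrivial $\Q$-split torus. Shapiro's lemma and Lemma 6.1 give $\delta(\Gamma_v)\leq n-n^{1/3}/2$, and the same bound follows for every simplex of $\Delta$.

Now let $\sigma=(T_0\subset\dots\subset T_s)$ be a simplex of $Y$, and let $t$ be the real rank of $T_s$. By Zariski density, the groups $\Gamma\cap T_i$ have strictly increasing positive ranks. They are discrete in $T_s(\R)$, so $s<t$. The group $\Gamma_\sigma$ has connected Zariski closure and normalizes $T_s$, so it centralizes $T_s$. By Lemma 6.1,
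\[
\dim\sigma+\delta(\Gamma_\sigma)\leq t+n-c\leq n-c/3\leq n-n^{1/3}/6.
\]
This proves the claim.

Put $n(q)=(6d(q))^3$. For $n\geq n(q)$, Theorem D and (6.1) show that $M$ has no $F$-structure of positive rank. Hence it does not collapse.\stopp

\noindent\textbf{Proof of Theorem B.} Let $M=M_1\times\dots\times M_q$, where $M_i$ is oriented, of dimension $n_i$, with fundamental group $\Gamma_i$. Put $n=\sum n_i$ and $\Gamma=\prod\Gamma_i$. Let $\Delta_i$ be the set of parabolic fixed points of $\Gamma_i$, and let $Y_i$ be the set of axes of its loxodromic elements. Set
\[
\Delta=\Delta_1*\dots*\Delta_q,\qquad Y=Y_1*\dots*Y_q.
\]
Then $\St=\bigotimes\St_i$, where $\St_i=\widetilde H_0(\Delta_i;\F)$. Let $W_i$ be $M_i$ with its cusps truncated. As in (6.1), $H_{n_i-1}(\Gamma_i;\St_i)=H_{n_i}(W_i,\partial W_i;\F)$. The K\"unneth formula gives $H_{n-q}(\Gamma;\St)\neq0$.

A nontrivial virtually abelian subgroup of $\Gamma$ has nontrivial image in some $\Gamma_i$. That image fixes exactly one vertex of $\Delta_i*Y_i$. So the fixed set in $\Delta*Y$ is a cone.

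The stabilizer in $\Gamma_i$ of $v\in\Delta_i$ acts freely on $\Delta_i-\{v\}$, so $\St_i$ is free over it. This gives $\delta(\Gamma_v)\leq n-n_i$. The stabilizer in $\Gamma_i$ of $v\in Y_i$ is infinite cyclic, so in that case $\delta(\Gamma_v)\leq n-n_i+1$. As $\dim Y=q-1$, the pair $(\Delta,Y)$ is a boundary system of type $(n,q,\min n_i-q)$. Theorem D now applies with $n'(q)=d(q)+q$.\stopp

\noindent\textbf{Proof of Theorem C.} Take $q\geq\max(c,3)$. Noncompact oriented hyperbolic manifolds of finite volume exist in every dimension $m\geq 2$, for instance from subgroups of $SO(m,1;\mathbb{Z})$. Choose $M_1,\dots,M_q$ as in the preceding proof, with all $n_i\geq n'(q)$ and with $n$ odd. Put $W=W_1\times\dots\times W_q$ and, after rounding corners,
\[
N=\partial(W\times[0,1]).
\]

Each $W_i$ has a handle decomposition with one $0$-handle and no $n_i$-handle. So $W\times[0,1]$ is built from $D^{n+1}$ by attaching handles of indices $i$ with $1\leq i\leq n-q$. Such a handle changes the boundary by a surgery of codimension $n-i+1\geq q+1$. Thus $N$ is obtained from $S^n$ by surgeries of codimension greater than $c$.

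The projection $N\to W\simeq B\Gamma$ has a section, so it is onto on $H_{n-q}(-;\St)$. This group is nonzero for $B\Gamma$. By Theorem D, $N$ does not collapse, and $\MinVol(N)>0$. Since $\MinVol(S^n)=0$, one surgery in the sequence changes the minimal volume from zero to a positive number.\stopp

\section{Remarks}

\textbf{7.1.} The obstruction depends only on the proper homotopy type. Let $M$ be one of the oriented manifolds used in the proofs of Theorems A and B. A proper map $N\to M$ of degree prime to $p$ is onto in homology with any local coefficients over $\F$. Hence, if an oriented $n$-manifold $N$ collapses, every proper map $N\to M$ has degree divisible by $p$.

\textbf{7.2.} The integers in (4.1) grow very quickly, and we have not tried to optimize them. Theorem A says nothing when the dimension is small compared with $n(q)$, as it is for $SL_{q+1}(\mathbb{Z})$. Nor does the proof give a lower bound for $\MinVol(M)$ that grows with the locally symmetric volume of $M$.

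\textbf{7.3.} The manifolds of Theorem C have infinite fundamental groups, and the proof uses this in an essential way. The theorem rules out a general surgery theorem for the minimal volume in any fixed codimension. It does not decide whether all simply connected closed manifolds of odd dimension have zero minimal volume.

\end{document}
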